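# Straight skeletons and motorcycle graphs in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheng, Mencel and Vigneron compute the straight skeleton of a polygon with $n$ vertices, $r$ of them reflex, in $O(n\log n\log r)$ time, provided its motorcycle graph is given. We strengthen this in two ways. First, we compute the motorcycle graph in $O(n\log n+r^{1+\varepsilon})$ time, even for degenerate input. The previous exponents were $4/3$, and $17/11$ for degenerate input. Second, for polygons in general position with any number of holes, we improve the reduction to $O(n\log n)$ time. We also compute positively weighted straight skeletons in general position in $O(n^{1+\varepsilon})$ time. All algorithms are deterministic.

## 1. Previous work and results

Let $P$ be a polygon with $n$ vertices, $r$ reflex vertices and $h$ holes. Move its edges inward at unit speed. The vertices of this *wavefront* trace the *straight skeleton*. In the *weighted* version, each edge has its own positive speed.

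A *motorcycle* is a point that moves at constant velocity until it reaches a wall or the track of another motorcycle. The tracks form the *motorcycle graph* [EE]. In the graph *induced* by $P$, the walls are the edges of $P$, and a motorcycle leaves each reflex vertex with that vertex's wavefront velocity. In degenerate cases, several motorcycles may crash together at a previously unvisited point. One new motorcycle, determined by them, may then be launched there in a direction not along an existing track [HH].

Theorem 1 of [CMV] computes the skeleton of any polygon from its induced motorcycle graph in $O(n\log n\log r)$ time. Bowers [B] obtains $O(n\log n\log(h+2))$. The best previous bounds for $m$ motorcycles are $O(m^{4/3+\varepsilon})$ [VY, M+] and, with launches, $O(m^{17/11+\varepsilon})$ [EE]. Near-linear bounds were known in special cases, such as a constant number of directions, or simple polygons with $O(\log n)$-bit coordinates [VY].

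Throughout, $0<\varepsilon\le1$ is an arbitrary constant.

**Theorem 1.** The motorcycle graph of $m$ motorcycles among $O(m)$ non-crossing walls can be computed in $O(m^{1+\varepsilon})$ time, including degenerate cases and launches. The graph induced by any polygon can be computed in $O(n\log n+r^{1+\varepsilon})$ time.

**Theorem 2.** Given a polygon in general position, with any number of holes, and its induced motorcycle graph, the straight skeleton can be computed in $O(n\log n)$ time.

**Theorem 3.** Straight skeletons can be computed from the polygon alone within the following bounds.

| Polygon (holes allowed) | Previous bound | New bound |
|---|---|---|
| General position | $O(n\log n\log(h+2)+r^{4/3+\varepsilon})$ [B, VY] | $O(n\log n+r^{1+\varepsilon})$ |
| Arbitrary | $O(n\log n\log r+r^{17/11+\varepsilon})$ [CMV, EE] | $O(n\log n\log r+r^{1+\varepsilon})$ |
| Weighted, general position | no better than $O(n^{17/11+\varepsilon})$ [EE] | $O(n^{1+\varepsilon})$ |

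The first row follows from Theorems 1 and 2. The second follows from Theorem 1 and [CMV]; using [B] instead replaces $\log r$ by $\log(h+2)$ in both columns. The third row is proved in Section 5. The constants depending on $\varepsilon$ are very large.

**Model and tools.** We use the real RAM, with roots of bounded-degree polynomials computed in constant time. We need three standard facts.

* **Nets** [HW]. A range space of bounded VC-dimension on at most $N$ elements has a subset of size $O(k\log k)$ that meets every range with more than $N/k$ elements.
* **Cuttings** [Cz]. Given $O(N)$ hyperplanes in fixed dimension, space can be partitioned into $k^{O(1)}$ relatively open, possibly unbounded simplices, each crossed by at most $N/k$ hyperplanes. "Crossed" means met but not contained. For constant $k$ this takes $O(N)$ deterministic time.
* **Real algebra** [BPR]. Quantifiers can be eliminated from a fixed first-order formula over the reals. A set of $p$ bounded-degree polynomials in $O(1)$ variables has $p^{O(1)}$ sign patterns, computable in $p^{O(1)}$ time.

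We also borrow periodic rebuilding from [AM], the removal of objects that occur in too many conflict lists from [Ch], and online rounding from [A+]. Disjointness was used to amortize ray shooting, in a different setting, in [IST].

## 2. Collision monitors

An *object* $i$ has a birth time $b_i$, a stop time $d_i\in(b_i,\infty]$, and a *front* $\Phi_i(t)$ for $t>b_i$. The front is one of the following:

* a point with constant velocity, called a *tip* if the velocity is nonzero;
* an open segment whose endpoints have constant velocities and whose line moves parallel to itself at nonzero speed. It is empty once it has shrunk to a point.

The *trace* of $i$ is $\bigcup_{b_i<t<d_i}\Phi_i(t)$.

> **Promise.** The traces of distinct objects are disjoint.

Stop times are revealed online. The *description* of an object consists of its motion, and of $d_i$ if this has been announced. It determines a *body* $B_i(t)$. If $d_i$ has been announced, the body is the trace. Otherwise it is $\bigcup_{b_i<u\le t}\Phi_i(u)$. For a fixed description, $B_i(t)$ is nondecreasing in $t$.

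A *hit* at time $t$ is a pair $(i,j)$ with $i\ne j$, where $i$ is a tip not yet announced as stopped and $\Phi_i(t)\in B_j(t)$. It is a *tie* if $j$ is also a tip arriving at that point at time $t$.

Each time $t$ has two consecutive *moments*, $t$ and $t^+$. A *monitor* is called at increasing moments.

* At moment $t$, the user may insert objects born before $t$. For every tip $i$ that has a hit, the monitor reports one hit $(i,j)$, which is not a tie if possible.
* At moment $t^+$, the user announces all stops at time $t$ and may insert objects born by time $t$. The monitor returns an *alarm* time greater than $t$, before which no further hit occurs among the present objects.

The user calls at both moments of an alarm time, and otherwise only to make updates. A call at $t$ is followed by one at $t^+$, unless the monitor is discarded. An object may be inserted after it has stopped, together with its stop time. The *capacity* of a monitor bounds the total number of insertions.

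**Theorem 4.** There is a monitor of capacity $N$ with total running time $O(N^{1+\varepsilon})$.

The idea is as follows. Because the traces are disjoint, in hindsight a few simple regions contain most of them, while each region meets only a few. We cannot know these regions in advance, but we can compete with them online. Each region we select gives a recursive subproblem.

## 3. Two lemmas

A *tile* is a point, an open segment, an open triangle or an open convex quadrilateral. Put $c=768$. A *region* is a union of $2(c+1)$ closed triangles.

**Lemma 5.** Let $k$ be sufficiently large and $N,M\ge k^2$. Let $\mathcal S$ and $\mathcal Q$ be subfamilies of one family of pairwise disjoint tiles, with $|\mathcal S|\le N$ and $|\mathcal Q|\le M$. There are $O(k\log k)$ regions, each meeting at most $N/k$ tiles of $\mathcal S$, such that all but $M/8$ tiles of $\mathcal Q$ lie entirely within one of the regions.

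*Proof.* Put $\eta=N/(13(c+1)k)\ge1$. Take a net of at most $\nu=\Theta(k\log k)$ tiles of $\mathcal S$, such that any tile in the plane that avoids the net meets at most $\eta$ tiles of $\mathcal S$. Sample each tile of $\mathcal Q$ independently with probability $p=\nu/M$. Call the net tiles and the sampled tiles *chosen*.

Choose the vertical direction so that no two distinct tile vertices are vertically aligned. Edges of chosen tiles do not properly cross, so subdividing them at the vertices of chosen tiles gives a plane graph. Enclose all tiles in a box. From each vertex of the graph, draw open vertical *threads* up and down to the next edge, also inside chosen tiles. This gives a trapezoidal decomposition. Each thread separates two trapezoids, and each trapezoid borders at most four threads.

We count incidences between threads and unchosen tiles of $\mathcal Q$. A thread that meets an unchosen tile avoids all chosen tiles. The tiles it meets therefore precede the first sampled tile along its ray. Their expected number is at most $1/p$, even when we condition on the tile that emits the thread being chosen. The expected number of incidences is thus at most
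$$8(\nu+pM)/p=16M.$$
By Markov's inequality, some sample has at most $3\nu$ tiles and at most $48M$ incidences. Fix it. The decomposition then has size $O(\nu)$.

Discard the tiles of $\mathcal Q$ that are chosen or contain a vertex of the decomposition. By disjointness there are $O(\nu)\le M/16$ of them. Also discard those meeting more than $c$ threads. There are at most $48M/c=M/16$ of these.

Let $q$ be a remaining tile. If $q$ meets an edge of the plane graph, disjointness forces $q$ to lie along that edge. Since $q$ contains no vertex, it lies in one closed trapezoid. Otherwise $q$ passes between trapezoids only through threads. In both cases $q$ is covered by at most $c+1$ closed trapezoids that are connected through threads. A graph of maximum degree four with $O(\nu)$ nodes has $O(\nu)$ connected sets of at most $c+1$ nodes. Take the corresponding unions as the regions.

A closed trapezoid splits into at most 13 tiles: its interior, at most six open boundary segments, and at most six points. Each of these lies inside a chosen tile or avoids all chosen tiles. So each meets at most $\eta$ tiles of $\mathcal S$, and a region meets at most $N/k$. ∎

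The next lemma adapts the online set cover algorithm of [A+].

**Lemma 6.** Let $\mathcal E$ be a known family of at most $u$ subsets of an $F$-element set, where $u\ge2$. Let $\beta\ge1$ be an integer. Initially one element is *open*. Members of $\mathcal E$ arrive online, possibly with repetitions, and each contains no element that is open when it arrives. One can open $O(\log u)$ elements after every $\beta$ arrivals so that each element belongs to at most $\beta\log_2(8F)$ arrivals. The time per arrival depends only on $F$ and $u$.

*Proof.* Give each element $C$ a weight $x_C=1/F$, and each $E\in\mathcal E$ a value $\pi_E=1$. Write $x(E)=\sum_{C\in E}x_C$. Call $E$ *unhit* if it has no open element. We maintain
$$\sum_{E\text{ unhit}}\pi_E\le u\qquad\text{and}\qquad \pi_E\ge u^{x(E)-1}.$$
These imply $x(E)\le2$ for unhit $E$.

After a batch of $\beta$ arrivals, let $f_C$ be the fraction of them that contain $C$. Increase $x_C$ by $y_C=f_Cx_C$. The sum of all $y_C$ is the average old weight of an arrival, so it is at most 2.

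Consider $s=\lceil4\ln u\rceil$ independent trials. Each opens element $C$ with probability $y_C/4$, and nothing with the remaining probability. The trials miss $E$ with probability $(1-y(E)/4)^s\le u^{-y(E)}$. Divide $\pi_E$ by this probability. This preserves the second invariant, and it preserves the expectation of the sum in the first. By exhaustive search, choose an outcome in which that sum does not increase.

A weight grows only when it is at most 2, so always $x_C\le4$. Taking the product over all batches gives $x_C=F^{-1}\prod(1+f_C)\ge F^{-1}2^{\sum f_C}$. Hence $\sum f_C\le\log_2(4F)$. An unfinished batch adds at most $\beta$ arrivals. ∎

## 4. Proof of Theorem 4

Let $k$ be a large power of two, depending only on $\varepsilon$, and put $\ell=\log_2k$. In this section $O(\cdot)$ hides constants independent of $k$, and $O_k(\cdot)$ hides constants depending on $k$.

If $N\le k^5$, test all pairs and use the infimum of future hit times as the alarm. By the promise, this alarm lies in the future and some object stops when it is reached. The total work is $O_k(1)$. Now assume $N>k^5$.

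### 4.1 The structure

The monitor works in *epochs*. Each epoch builds its own child monitors and discards them when it ends. Let $S$ be the set of objects present at the start of the epoch. For $s\in S$, let $B^0_s(t)$ be the body given by its description at that start. Objects inserted later are *new*. When there are more than $N/\ell$ new objects, we immediately start another epoch.

**Cells.** A pair $(R,t)$, consisting of a region and a time, has $O(1)$ real parameters. For $s\in S$, the predicate "$B_s^0(t)$ meets $R$" is determined by the signs of $O(1)$ bounded-degree polynomials in these parameters. Taking the monomials as coordinates turns these polynomials into $O(N)$ hyperplanes in fixed dimension. Compute a cutting for them.

For a simplex $\Delta$, let $L_\Delta$ consist of the objects with a hyperplane crossing $\Delta$, together with the other objects whose signs on $\Delta$ make the predicate true. Call $\Delta$ a *cell* if $|L_\Delta|\le3N/k$. There are $F=k^{O(1)}$ cells. Identifying $(R,t)$ with its lifted point, we have:

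* **(C1)** If $(R,t)\in\Delta$ and $B_s^0(t)$ meets $R$, then $s\in L_\Delta$.
* **(C2)** If at most $2N/k$ of the bodies $B^0_s(t)$ meet $R$, then $(R,t)$ lies in a cell.

**Requests.** Every object issues a *request*, carrying its current description, at the start of the epoch or on insertion. If its stop is announced later in the epoch, it cancels that request and issues a second one. For a request $q$ and a cell $\Delta$, define
$$V(\Delta,q)=\{t:\ \text{there is }(R,t')\in\Delta\text{ with }t\le t'\text{ and }B_q(t)\subseteq R\}.$$
These sets of times are downward closed, so any two are comparable by inclusion. We say that such a set contains the moment $t^+$ if it contains a time greater than $t$.

Each set is defined by a formula of constant size and is computable in constant time. Let $\mathcal E$ be the family of all sets
$$\{\Delta: V(\Delta,q)\supsetneq V(\Delta',q)\},$$
where $\Delta'$ ranges over cells and $q$ over all possible descriptions. These comparisons depend on the signs of $k^{O(1)}$ bounded-degree polynomials in the parameters of $q$. Hence $|\mathcal E|=k^{O(1)}$, and $\mathcal E$ can be computed in $O_k(1)$ time.

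**Rounds.** There are rounds $0,\dots,J$, where $J=3\ell+1$. Round $j$ has quota $M_j=2N/2^j$, so $M_J=N/k^3$. Each round $j<J$ runs its own copy of Lemma 6 on the cells, with $\beta_j=\lfloor M_j/(k\ell^3)\rfloor$.

Every request starts in round 0. When $q$ enters a round $j<J$, we do the following.

1. Assign $q$ to the open cell $\Delta_q$ of that round for which $V(\Delta_q,q)$ is largest.
2. Give $E(q)=\{\Delta:V(\Delta,q)\supsetneq V(\Delta_q,q)\}$ to Lemma 6 as an arrival. It contains no open cell.
3. As soon as the current moment is outside $V(\Delta_q,q)$, *promote* $q$ to round $j+1$, unless it has been cancelled. This may happen immediately.

If a round would receive more requests in total than its quota, the epoch *overflows* and ends. We start the next epoch at $t^+$, where $t$ is the current time, after the stops at $t$ have been announced.

If the overflow occurs at moment $t$, we first find the hits directly in $O(N\log N)$ time. Sorting finds coincident tips. One plane sweep locates the tips among the disjoint parts of the traces swept before $t$. Another locates them among the current segment fronts, which by the promise do not properly cross.

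**Children.** There are three kinds of child monitors.

* *Bins.* The requests assigned to a given cell $\Delta$ in a given round are grouped, in order of arrival, into bins of at most $\lceil N/k\rceil$ requests. A bin is created when first needed. It is loaded with the non-heavy objects of $L_\Delta$, and then receives the objects of its requests. An object of $S$ becomes *heavy* once it has been loaded into $\ell^6$ bins.
* *Fallback monitors.* Split $S$ evenly among $k$ monitors. The object of each request that reaches round $J$ is inserted into all of them.
* *One extra monitor* receives all new objects and all heavy objects.

Objects enter children with their current descriptions. Duplicate insertions are ignored, and objects are never removed. Each stop is forwarded to all children containing the object.

At a call, we process the updates and then the promotions. We then call the children that have updates or are due to be called, and combine their reports. The alarm is the minimum of the children's alarms and the values $\sup V(\Delta_q,q)$ of the active assignments.

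### 4.2 Correctness

It suffices to show that the two objects of a hit at time $t$ share a child, provided every active assignment has $t\in V(\Delta_q,q)$. This proviso holds after the promotions at moment $t$, and at all times strictly between a call and its alarm.

If each of the two objects is new or heavy, they share the extra monitor. Otherwise one of them is a non-heavy $s\in S$. Let $q$ be the active request of the other. If $q$ is in round $J$, the objects share a fallback monitor.

If not, there is $(R,t')\in\Delta_q$ with $t\le t'$ and $B_q(t)\subseteq R$. The point of the hit lies in $B_q(t)$, and also in $B_s(t)\subseteq B_s^0(t')$. By (C1), $s\in L_{\Delta_q}$. So $s$ was loaded into the bin of $q$.

### 4.3 Overflows are rare

**Lemma 7.** If an epoch overflows at moment $t$ or $t^+$, then more than $N/k$ objects of $S$ have a stop time that is at most $t$ and was unannounced at the start of the epoch.

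*Proof.* Call these objects *stale*, and suppose there are at most $N/k$ of them. Round 0 receives at most $2N$ requests. So the overflow is in some round $j+1$, while round $j$ has received at most $M_j$ requests.

Choose $t'>t$ so that no object stops in $(t,t']$, and truncate all traces at a time later than $t'$. The truncated traces are disjoint tiles. Apply Lemma 5 with $M=M_j$, taking $\mathcal S$ from the objects of $S$ and $\mathcal Q$ from the objects whose requests entered round $j$.

For non-stale $s$, the body $B_s^0(t')$ lies in the truncated trace of $s$. Each of the $O(k\ell)$ regions $R$ therefore meets at most $2N/k$ bodies $B^0_s(t')$. By (C2), $(R,t')$ lies in a cell $\Delta_R$.

The exceptional tiles of Lemma 5 account for at most $2\cdot M_j/8$ requests. Let $q$ be any other request promoted from round $j$. Some region $R$ contains its truncated trace, and hence the closure of that trace.

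If $q$ carries an announced stop, then $V(\Delta_R,q)$ contains all times up to $t'$. Otherwise it contains all times up to $\min(t',d_q)$, and $q$ is cancelled at moment $d_q^+$, before any promotions. In both cases $V(\Delta_R,q)$ contains the moment at which $q$ was promoted. The set $V(\Delta_q,q)$ does not contain that moment, so $\Delta_R\in E(q)$.

By Lemma 6, the number of such requests is at most
$$O(k\ell)\cdot\beta_j\log_2(8F)=O(M_j/\ell)\le M_j/4.$$
In total, at most $M_j/2=M_{j+1}$ requests are promoted from round $j$. This contradicts the overflow. ∎

In particular, an epoch started at $t^+$ cannot overflow at that same moment. Different overflows have disjoint sets of stale objects. So if $z$ stops are announced to the monitor, the number of epochs is at most
$$1+\ell+zk/N. \tag{1}$$

### 4.4 Running time

Consider one epoch. Each round opens $O(k\ell^4)$ cells, and there are at most $\sum_jM_j\le4N$ assignments. There are thus $O(k\ell^5)$ bins and fallback monitors, each of capacity at most $5N/k$. The bins are loaded with $O(N\ell^5)$ objects in total, so $O(N/\ell)$ objects become heavy. The extra monitor therefore has capacity $O(N/\ell)$.

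A stop is forwarded to at most $\ell^6+J$ bins, one fallback monitor and the extra monitor. The only exception concerns objects that reached round $J$. They cause at most $kM_J=N/k^2$ further forwarded stops per epoch.

First ignore the cost of relaying calls, alarms and reports through the recursion. The remaining local work is $O_k(N\log N)$ per epoch. We prove by induction on $N$ that the work of a monitor and its descendants is at most
$$AN^\varepsilon(N+kz) \tag{2}$$
for a sufficiently large constant $A$.

Apply (2) to the children. In one epoch, the local work, the children's capacity terms and the exceptional forwarded stops sum to
$$O_k(N\log N)+AN^{1+\varepsilon}\cdot O\!\left(\ell^5k^{-\varepsilon}+\ell^{-1-\varepsilon}+k^{-1}\right).$$
Choosing $k$ large, and then $A$ large, makes this at most $AN^{1+\varepsilon}/(2(1+\ell))$. By (1), the sum over all epochs is at most $\frac12AN^\varepsilon(N+kz)$.

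The other forwarded stops contribute
$$AN^\varepsilon kz\cdot O\!\left(\ell^6k^{-\varepsilon}+\ell^{-\varepsilon}\right)\le\tfrac12AN^\varepsilon kz$$
for large $k$. This proves (2).

The recursion has depth $O(\log N)$, and each monitor has $O_k(1)$ children at a time. Every relayed item can be charged to an update, promotion or direct computation in the monitor or a descendant. Relaying therefore costs an extra factor of $O_k(\log N)$. Since $z\le N$, rescaling $\varepsilon$ proves Theorem 4. ∎

## 5. Motorcycle graphs and weighted skeletons

**Proof of Theorem 1.** Represent each motorcycle by a tip, and each open wall segment by a tip that has already stopped. Put one stationary point object at every wall vertex and starting point that is not already in a trace.

At each alarm, stop all tips that have a hit. If the hits reported at a point $p$ are ties, then $p$ belongs to no trace. In that case insert a stationary object at $p$, and launch a new motorcycle if the rule requires one.

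By induction over time, the traces are disjoint and cover exactly the walls and the closed tracks drawn so far. Hence the hits are exactly the crashes. Each launch consumes at least two motorcycles, so there are $O(m)$ objects. Theorem 4 gives the first claim.

For the induced graph, we replace $\partial P$ by $O(r)$ walls. Assume $r\ge1$, and rotate so that the vertices have distinct $x$-coordinates. Break $\partial P$ at reflex vertices and at local extrema of $x$. At most $r+2$ of these extrema are convex, so there are $O(r)$ chains.

Inside a bounding box, draw vertical segments from the break vertices through the exterior of $P$. This cuts the exterior into $O(r)$ pieces of the form
$$\{(x,y):x_1\le x\le x_2,\ g_1(x)\le y\le g_2(x)\},$$
with $g_1$ concave and $g_2$ convex. In each piece, find a segment separating the two graphs by linear programming. The walls are these separators, the vertical segments, the break vertices and the box. The construction takes $O(n\log n)$ time.

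Run the algorithm with these walls, allowing launches only in the interior of $P$. Suppose a motorcycle reaches $\partial P$ at a point not on a wall, say on the graph of $g_1$. Along its line, $y-g_1(x)$ is convex, negative just before that point, and zero at it. It is therefore positive afterwards. So the motorcycle stays outside $P$ until it crashes, at the latest on the separator or a vertical side.

The process inside $P$ is thus unchanged. Each track meets $\partial P$ in $O(1)$ points, so a plane sweep clips all tracks to $P$ in $O(n\log n)$ time. ∎

**Proof of the weighted bound in Theorem 3.** Here general position means that no two edges are parallel and that the only events are the usual ones: an edge or a triangle collapses, or one vertex splits one edge. There are $O(n)$ events [EE].

Represent each wavefront vertex by a tip, and each open wavefront edge by a segment front. At an event, stop the $O(1)$ objects whose motion changes and insert their successors. With positive speeds the polygon shrinks monotonically and no point is swept twice. So the promise holds.

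For the same reason, a hit occurs exactly when a wavefront vertex meets another current vertex or edge, that is, at an event. The monitor therefore drives the whole simulation with $O(n)$ objects. ∎

## 6. Proof of Theorem 2

Let $T(p)$ be the time at which the wavefront reaches $p$, and put $T=0$ outside $P$. The graph of $T$ over $P$ is the *roof*. Its faces have slope 1, so $T$ is 1-Lipschitz. A *valley* is the path of a reflex wavefront vertex.

A *site* is an edge of $P$ with weight $w=0$, or a track with $w(q)$ equal to the motorcycle's arrival time at $q$.

As in [CMV], general position means that skeleton vertices have degree 1 or 3 and that no two motorcycles reach a point simultaneously. We also exclude parallel edges, and accidental contacts between the roof and a lifted track beyond its valley. Rotate so that vertices have distinct $x$-coordinates and no track is vertical. We use two facts from [CV], restated in [CMV, Section 2].

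* **(R1)** Each track begins with its valley. We have $T=w$ on the valley and $T<w$ on the rest of the track.
* **(R2)** From each point of the roof, a segment of slope 1, possibly of length zero, descends on the roof to a polygon edge or a valley.

For a site $\sigma$, define
$$D_\sigma(p)=\min_{q\in\sigma}\bigl(w(q)+|p-q|\bigr).$$
This function is convex and 1-Lipschitz. Motorcycles have speed greater than 1, so $w$ has slope less than 1. Hence the minimizer, called the *foot* of $p$, is unique, and $D_\sigma=w$ on $\sigma$.

**Lemma 8.** On $P$ we have $T=\min_\sigma D_\sigma$, even if tracks are replaced by prefixes containing their valleys. At an interior point of an edge or valley, only that site attains the minimum.

*Proof.* Since $T$ is 1-Lipschitz and $T\le w$ on every site, $T\le D_\sigma$. By (R2), equality holds for some edge or valley.

The second claim is immediate for edges. Near an interior point $q$ of a valley, $T$ is the maximum of two different affine functions of slope 1. So $T$ does not decrease at unit rate in any direction from $q$. Another minimizing site with foot $q'\ne q$ would give such a direction. A foot $q'=q$ would mean that two motorcycles arrive simultaneously. ∎

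We treat tracks heading right and tracks heading left separately, using a variant of Fortune's sweep [F].

**Lemma 9.** In $O(n\log n)$ time we can compute a prefix of each right-heading track, containing its valley, with the following property. If $f_+$ is the minimum of $D_\sigma$ over these prefixes and all edges, then $f_+=w$ on every prefix. We also obtain a subdivision with $O(n)$ edges of bounded degree, in which each face is labelled by a site attaining $f_+$.

*Proof.* Orient the edges from left to right. Every site now starts at a polygon vertex, and the *key* $x(q)+w(q)$ strictly increases along it.

Grow all sites in order of key. *Cut* a track at its first point $q$, other than its start, where $D_\tau(q)\le w(q)$ for another site $\tau$ as grown so far. Any point $q'$ with $w(q')+|q-q'|\le w(q)$ has key at most that of $q$, so later growth does not affect this decision. By Lemma 8, no valley is shortened. By construction, $f_+=w$ on the retained prefixes.

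*The beach line.* For fixed $y$, the function $x+D_\sigma(x,y)$ is convex and nondecreasing in $x$. As $x\to-\infty$, it tends to the starting key of $\sigma$. For each sweep value $s$ above that key, it therefore equals $s$ at a unique $x=\xi_\sigma(y,s)$. This value is continuous in $(y,s)$ and depends only on the points of $\sigma$ with key at most $s$.

The *beach line* is the curve $x=\max_\sigma\xi_\sigma(y,s)$. Unless $s$ is the key of a polygon vertex, it is the level set $x+f_+=s$. Label each point by the site of least index that attains $f_+$ there. An *arc* is a maximal open interval of the beach line with one label, ignoring isolated points.

*Arcs appear only at polygon vertices.* From a point $p$ on an arc of $\sigma$, go straight to its foot $q$, and then back along $\sigma$. The site $\sigma$ attains $f_+$ along $pq$, and any other site that does so at a point of $pq$ also attains $f_+$ at $p$. Interior points of the retained site $\sigma$ have no other minimizing site. So the whole path has label $\sigma$, except possibly at the start of $\sigma$. In the coordinates $(y,\,x+f_+)$, the path has at most two straight links and is strictly descending.

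Paths from distinct points of an arc are disjoint until they reach $\sigma$. Every point of $\sigma$, other than a polygon vertex or a cut point, has a neighbourhood labelled $\sigma$. A cut point is tied by another site with a different foot. By the triangle inequality, it is therefore the foot of at most one ray of points labelled $\sigma$.

Consequently each arc can be followed continuously backwards in $s$, with positive length, until it reaches a polygon vertex of its site. Away from polygon vertices, the sequence of arcs thus changes only when an arc shrinks to a point and disappears.

*Cuts are detected between neighbours.* Suppose the track $\sigma$ is cut at $q$ by a site with foot $q'\ne q$. The two affine functions of slope 1 that agree with $w$ on $\sigma$ are lower bounds for $D_\sigma$. Hence $D_\sigma(p)>w(q)-|p-q|$ for $p\ne q$. On the segment $q'q$ we have $f_+(p)=w(q)-|p-q|$, so its points other than $q$ are not labelled $\sigma$.

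These points are swept no later than $q$, and they converge to $q$. So does the growing end of $\sigma$, which lies on an arc of $\sigma$. By the time the sweep reaches $q$, an arc of $\sigma$ is therefore adjacent to an arc of a site that ties with it at $q$.

*The algorithm.* Keep the arcs in a balanced search tree, and keep three kinds of events in a priority queue.

1. At a polygon vertex, locate its $y$-coordinate on the beach line. Update the envelope locally, using the arcs there and the at most three sites incident to the vertex.
2. When an arc shrinks to a point, delete it. Merge its neighbours if they have the same label.
3. For each pair of adjacent arcs, schedule the first cut of either site by the other. When a site is cut, recompute the events involving its arcs.

Each event time is determined by $O(1)$ sites. Only events of the first kind create arcs, and each creates $O(1)$. Each site is cut at most once. So there are $O(n)$ tree and queue operations. The arc endpoints trace the required subdivision. ∎

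The mirror-image sweep gives a function $f_-$ for the edges and the left-heading tracks. By Lemma 8, $T=\min(f_+,f_-)$ on $P$.

**Lemma 10.** The endpoint $q$ of every valley, and another site $\tau$ with $D_\tau(q)=w(q)$, can be found in $O(n\log n)$ total time.

*Proof.* By symmetry, consider the right-heading prefixes. On them $T=\min(w,f_-)$. By (R1), the test "$f_-<w$" is false on the valley and true after it.

Suppose the test is false at the end of a prefix. Then that end is the valley endpoint. It is not a crash point, since $T<w$ at crash points. So it is a cut point, and the cut supplies $\tau$. For all other prefixes, we search simultaneously for the point where the test changes.

Clip the subdivision of $f_-$ to a box and split its edges into $x$-monotone arcs. Build Preparata's trapezoid tree [P] in $O(n\log n)$ time. This construction uses only the vertical order of the arcs, and has the following properties:

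* The depth is $O(\log n)$, and each leaf lies in one face.
* Each internal node splits a trapezoid along a spanning arc or a vertical segment.
* Each arc meets $O(\log n)$ vertical splitters, and the arcs meeting each splitter are obtained in vertical order.

The prefixes do not cross, so a plane sweep sorts them consistently with the above–below relation. Pass them down the tree in this order. For each, maintain a subsegment that contains the valley endpoint and lies in the current trapezoid.

At an arc split, the subsegment is divided at $O(1)$ points, where the arc's labels give $f_-$. At a vertical split, merge the subsegments crossing the splitter with its sorted list of arcs. This gives the face, and hence $f_-$, at every crossing. In either case, the test tells us which part to keep.

At a leaf, $f_-=D_\tau$ for one site $\tau$, and we finish in constant time. Each prefix costs $O(1)$ per level, and the arc lists have total length $O(n\log n)$. ∎

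It remains to simulate the wavefront. Keep the collapse times of its edges in a priority queue. For each polygon edge, keep its current wavefront pieces in a search tree, ordered along their common line.

Every split event occurs at a valley endpoint $q$, at the known time $w(q)$. Near such an event,
$$T=\min(\max(\lambda_1,\lambda_2),\lambda_3),$$
where the affine functions $\lambda_1,\lambda_2$ belong to the valley and $\lambda_3$ belongs to the edge being split. The only direction of unit-rate descent from $q$ is $-\nabla\lambda_3$. The direction from $q$ to its foot on the site $\tau$ of Lemma 10 is such a direction. It therefore identifies the polygon edge, by binary search among the edge normals.

So at each valley endpoint we look up this edge and search its current pieces for $q$. If $q$ is interior to a piece, we perform the split. Otherwise the valley ends in a collapse, which the priority queue handles. There are $O(n)$ events, each taking $O(\log n)$ time. This proves Theorem 2 and completes the proof of Theorem 3. ∎

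## References

* [A+] N. Alon, B. Awerbuch, Y. Azar, N. Buchbinder, J. Naor. The online set cover problem. *SIAM J. Comput.* 39, 2009.
* [AM] P. K. Agarwal, J. Matoušek. Dynamic half-space range reporting and its applications. *Algorithmica* 13, 1995.
* [B] J. C. Bowers. Faster reductions from straight skeletons to motorcycle graphs. arXiv:1405.6260.
* [BPR] S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*. Springer, 2006.
* [Ch] T. M. Chan. A dynamic data structure for 3-d convex hulls and 2-d nearest neighbor queries. *J. ACM* 57, 2010.
* [CMV] S.-W. Cheng, L. Mencel, A. Vigneron. A faster algorithm for computing straight skeletons. arXiv:1405.4691.
* [CV] S.-W. Cheng, A. Vigneron. Motorcycle graphs and straight skeletons. *Algorithmica* 47, 2007.
* [Cz] B. Chazelle. Cutting hyperplanes for divide-and-conquer. *Discrete Comput. Geom.* 9, 1993.
* [EE] D. Eppstein, J. Erickson. Raising roofs, crashing cycles, and playing pool. *Discrete Comput. Geom.* 22, 1999.
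* [F] S. Fortune. A sweepline algorithm for Voronoi diagrams. *Algorithmica* 2, 1987.
* [HH] S. Huber, M. Held. Theoretical and practical results on straight skeletons of planar straight-line graphs. *SoCG*, 2011.
* [HW] D. Haussler, E. Welzl. ε-nets and simplex range queries. *Discrete Comput. Geom.* 2, 1987.
* [IST] M. Ishaque, B. Speckmann, C. D. Tóth. Shooting permanent rays among disjoint polygons in the plane. *SIAM J. Comput.* 41, 2012.
* [M+] N. Mamano, A. Efrat, D. Eppstein, D. Frishberg, M. Goodrich, S. Kobourov, P. Matias, V. Polishchuk. Euclidean TSP, motorcycle graphs, and other new applications of nearest-neighbor chains. arXiv:1902.06875.
* [P] F. P. Preparata. A new approach to planar point location. *SIAM J. Comput.* 10, 1981.
* [VY] A. Vigneron, L. Yan. A faster algorithm for computing motorcycle graphs. arXiv:1303.5958.
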